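\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cd}{{\mathbb{C}^2}}
\newcommand{\la}{\lambda}
\newcommand{\lo}{{\lambda_0}}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\title[Independent tangencies and the bifurcation measure]{Independent homoclinic tangencies and the bifurcation measure for polynomial automorphisms of $\cd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

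\begin{document}

\begin{abstract}
Dujardin and Lyubich proved that in a moderately dissipative family of polynomial automorphisms of $\cd$, every map is a limit of weakly stable maps or of maps with a homoclinic tangency. We show, with no assumption on the Jacobian, that one tangency can be replaced by as many independent generic tangencies as the family has effective parameters. We then prove that in every dissipative family the closure of these parameters is exactly the support of the higher powers of the bifurcation current. In particular, for moderately dissipative H\'enon maps of a given degree, the support of the bifurcation measure is the whole bifurcation locus.
\end{abstract}

\maketitle

\section*{Introduction}

According to a conjecture of Palis, homoclinic tangencies should account for all bifurcations of surface diffeomorphisms. Tangencies also generate one another. Gonchenko, Turaev and Shilnikov \cite{gts} showed that a single tangency can be perturbed into tangencies of arbitrary number and order. Their perturbations are chosen freely in an infinite dimensional space. In a prescribed family there cannot be more independent tangencies than parameters, and one would like to know where this bound is attained.

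In one complex variable the corresponding question is governed by the powers of the bifurcation current $dd^cL$, where $L$ is the Lyapunov exponent of the measure of maximal entropy \cite{bb}. Parameters at which $k$ critical points fall independently on repelling cycles lie in the support of $(dd^cL)^k$ \cite{be,g}. These supports shrink as $k$ grows, since one critical point may bifurcate while the others stay in attracting basins. Astorg and Bianchi \cite{ab} discovered that this hierarchy collapses for polynomial skew products. Those maps still have a critical set. Our purpose is to establish the collapse for automorphisms, which have none.

\medskip

Let $\HH$ be the affine variety of compositions of H\'enon maps $(x,y)\mapsto(P_i(x)-b_iy,x)$, where the $P_i$ are monic and centered, of fixed degrees $d_i\geq2$. Put $d=\prod d_i$. A \emph{family} $(f_\la)_{\la\in\La}$ is a holomorphic map from a connected complex manifold to $\HH$. Outside a proper analytic subset, any holomorphic family of automorphisms of dynamical degree $d\geq 2$ is locally conjugate to one of these \cite[Prop.~1.1]{dl}. A parameter is \emph{weakly stable} if near it the closure $J^*$ of the saddle points moves under an equivariant branched holomorphic motion. The other parameters form the \emph{bifurcation locus}. We write $\TT$ for the closure of the set of parameters with a non-persistent homoclinic tangency.

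Dujardin and Lyubich \cite{dl} considered \emph{moderately dissipative} families, those with $|\Jac f_\la|<d^{-2}$. They proved that weakly stable maps and maps with a homoclinic tangency are together dense, and more precisely that $\TT$ is the bifurcation locus.\footnote{The tangencies built in \cite[\S8]{dl} are non-persistent, and the reverse inclusion is \cite[Cor.~3.6]{dl}. We number the sections of \cite{dl} without counting its introduction.} Dujardin \cite{d2} showed that the tangency can be taken quadratic, with positive speed. He also showed that in the full parameter space some hypersurfaces of persistent tangency contain further bifurcations. He suggested that $\dim\La$ independent tangencies should then occur on a dense subset of the bifurcation locus.

To count parameters in an arbitrary family, call a germ of submanifold at $\lo$ \emph{isospectral} if the multipliers of every saddle of $f_\lo$ are constant along it. The \emph{rank} $r$ of the family is the least codimension of an isospectral germ. The rigidity theorem of Cantat and Dujardin \cite{cd} implies that $r=\dim\La=d$ for the space of all H\'enon maps of degree $d$ (see \S\ref{subs:rigid}). A quadratic tangency has order $1$. Several tangencies \emph{unfold generically} if all their splitting parameters have independent differentials (see \S\ref{subs:tang}).

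\begin{thmA}
Let $(f_\la)_{\la\in\La}$ be a family of rank $r$, and let $k_1,\dots,k_l$ be positive integers with $k_1+\dots+k_l\leq\max(r,1)$. Then every parameter is a limit of weakly stable parameters, or of parameters with $l$ generically unfolding homoclinic tangencies of orders $k_1,\dots,k_l$.
\end{thmA}

Nothing is assumed about the Jacobian, so conservative families are allowed. A generic unfolding requires $k_1+\dots+k_l\leq\dim\La$, so the bound is optimal when $r=\dim\La$. Here is a more precise form.

\begin{thmAp}
Under the same assumptions, the parameters with $l$ generically unfolding homoclinic tangencies of orders $k_1,\dots,k_l$ are dense in $\TT$. Moreover $\TT$ contains every bifurcation parameter whose Julia set is disconnected.
\end{thmAp}

Our second main result says that these multiple tangencies are abundant enough to carry Monge--Amp\`ere mass. Let $L(\la)$ be the positive Lyapunov exponent of the measure of maximal entropy of $f_\la$. It is plurisubharmonic (psh) and continuous \cite{bs3,d1}, so the currents $(dd^cL)^k$ are well defined.

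\begin{thmB}
Let $(f_\la)_{\la\in\La}$ be a family of rank $r\geq2$. Then $\TT\subset\supp(dd^cL)^k$ for $1\leq k\leq r$. If the family is dissipative, that is $|\Jac f_\la|<1$, then
$$\TT=\supp(dd^cL)^2=\dots=\supp(dd^cL)^r.$$
\end{thmB}

\begin{corC}
In the space of dissipative H\'enon maps of degree $d$, the following sets coincide:
\begin{enumerate}[{\rm(i)}]
\item the support of the bifurcation measure $(dd^cL)^d$;
\item the closure of the maps with $d$ generically unfolding quadratic homoclinic tangencies;
\item the closure of the maps with a generically unfolding homoclinic tangency of order $d$.
\end{enumerate}
They agree with the bifurcation locus in the region $|\Jac f|<d^{-2}$, and also in the region where the Julia set is disconnected.
\end{corC}

We do not prove that $\TT$ is the whole bifurcation locus for every Jacobian. The parameters that our arguments could miss lie on the boundary of the set of stably connected maps or of the set of unstably connected maps. Nor do we address whether weakly stable maps are generically hyperbolic.

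\medskip

Let us describe the proofs. If the Julia set is disconnected, many homoclinic points are trapped in compact parts of the stable and unstable manifolds, so they can only bifurcate by colliding. If it is persistently connected, a result of \cite{dl} gives stability. This yields a first tangency without semi-parabolic implosion. We make it generic by comparing slopes, an idea of Takens \cite{t} which was carried to the complex setting in \cite{d2} under a non-resonance condition.

Further tangencies come from the modulus $\log|s|/\log|u|$ of Palis \cite{p}, as in \cite{gts,d2}. To repeat this step we need a modulus that still varies on the locus where the previous tangencies persist. Proposition~\ref{prop:rigid} provides one, by an algebraic argument. The tangencies are then merged by the rescaling method of \cite{gts}.

For Theorem B there is no critical point whose activity current could be compared with $dd^cL$. Instead we cut the derivative cocycle whenever an orbit makes a prescribed passage near the tangency. This writes $L$ as a psh function, plus a term with a logarithmic well along the tangency hypersurface, minus an error caused by the cuts. We control the error by an exponential tail estimate, uniform in $\la$, and by averaging over the passages supplied by a horseshoe of almost maximal entropy. The tail estimate is an area computation. It reflects the principle that stretches of orbit without expansion cost entropy, used for real surfaces in \cite{bcs}.

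\medskip

Section~\ref{sec:prel} collects preliminaries. In Part 1 we find one generic tangency (\S\ref{sec:one}) and prove Theorems A and A$'$ (\S\ref{sec:many}). Part 2 contains the tail estimate (\S\ref{sec:tail}) and the proofs of Theorem B and Corollary C (\S\ref{sec:mass}). We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. The unit disk is $\dd$, and $dd^c\log|t|=\delta_0$. The parameter is often omitted from the notation.

\section{Preliminaries}\label{sec:prel}

\subsection{Basics}
We use the standard notation $K^\pm$, $K$, $J^\pm$, $J$, $G^\pm$ and $\mu=dd^cG^+\wedge dd^cG^-$. The Green functions $G^\pm$ are jointly continuous, and pluriharmonic where they are positive. The sets $K_\la$ are locally uniformly bounded. The inverse of a family is locally conjugate to a family, and inversion changes $L$ by the pluriharmonic function $\log|\Jac f|$. We rely on the following facts.

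\begin{enumerate}[(F1)]
\item The measure $\mu$ is ergodic, of entropy $\log d$, with exponents $L\geq\log d$ and $\log|\Jac f|-L\leq-\log d$. Its support is $J^*$, which contains all homoclinic points. For any saddles $p$ and $q$, the manifolds $W^u(p)$ and $W^s(q)$ have transverse intersections other than $p$ and $q$ \cite{bs3,bls}.
\item Counted with multiplicity, $f^n$ has $d^n$ fixed points, and $(1-o(1))d^n$ of them are saddles. They equidistribute towards $\mu$, and the mean of their unstable exponents tends to $L$ \cite{fm,bls2}.
\item The map $f$ is \emph{unstably disconnected} if $W^u(p)\cap K^+$ has a compact component in $W^u(p)\simeq\cc$ for some, equivalently every, saddle $p$. Otherwise it is \emph{unstably connected}. In that case $L=\log d$, and $G^+$ has no critical point on $W^u(p)\setminus K^+$. The stable notions are defined using $f^{-1}$. The set $J$ is disconnected if and only if $f$ is both stably and unstably disconnected. Dissipative maps are stably disconnected \cite{bs6}.
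\end{enumerate}
Let $\DD\subset\La$ be the set of parameters for which $J$ is disconnected.

\begin{lem}\label{lem:psh}
Let $\varphi$ be continuous and psh near $\widehat K=\{(\la,z):z\in K_\la\}$. Then $\la\mapsto\int\varphi(\la,\cdot)\,d\mu_\la$ is continuous and psh. It is constant if $\varphi$ is locally constant.
\end{lem}

\begin{proof}
Continuity follows from that of $G^\pm$. The fixed points of $f^n_\la$ form a finite branched cover of $\La$. So the average of $\varphi$ over them is psh, and it is constant if $\varphi$ is locally constant. Let $n\to\infty$ and use (F2).
\end{proof}

\subsection{Tangencies}\label{subs:tang}
A \emph{stable disk} of a saddle $p$ is a holomorphic family of relatively compact disks in $W^s(p_\la)$, for $\la$ near $\lo$. Unstable disks are defined likewise. Suppose that an unstable disk and a stable disk have an isolated tangency at $\lo$. In suitable coordinates both are graphs over a variable $t$. Let $g(\la,t)$ be the difference of the two graphs. The tangency has \emph{order} $k$ if $g(\lo,\cdot)$ has a zero of multiplicity $k+1$. It is \emph{non-persistent} if the discriminant of the Weierstrass polynomial of $g$ is not identically zero.

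Let $t(\la)$ solve $\fr_t^kg=0$. The \emph{splitting parameters} are the $k$ functions $\fr_t^jg(\la,t(\la))$, $0\leq j<k$. Tangencies of orders $k_1,\dots,k_l$ \emph{unfold generically} if their $\sum k_i$ splitting parameters have independent differentials. Equivalently,
$$(\la,t_1,\dots,t_l)\longmapsto\big(\fr_t^jg_i(\la,t_i)\big)_{1\leq i\leq l,\ 0\leq j\leq k_i}$$
is a submersion, a condition which does not depend on coordinates. The tangencies then persist with their orders along a submanifold of codimension $\sum k_i$, which we call their \emph{locus}. By the implicit function theorem, slightly perturbed disks again have generically unfolding tangencies of the same orders, along a nearby locus.

\subsection{Dynamics near a saddle}
Let $p$ be a saddle of $f_\lo$. We denote by $F$ an iterate of $f$ that fixes all saddles under discussion, and by $u=u_p(\la)$ and $s=s_p(\la)$ the unstable and stable multipliers of $F$ at $p$. Take a chart around $\overline\dd^2$, holomorphic in $\la$, in which $W^u_{\rm loc}(p)$ is the $x$-axis and $W^s_{\rm loc}(p)$ is the $y$-axis. Then
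$$F(x,y)=\big(ux(1+a),\,sy(1+b)\big),\qquad |a|,|b|\leq\e_0(|x|+|y|),$$
and rescaling makes $\e_0$ as small as we like.

The map $F$ is a crossed mapping of degree one \cite{ho}. So for $(x,y)\in\dd^2$ there is a unique orbit segment $(x_j,y_j)_{0\leq j\leq n}$ in $\dd^2$ with $x_n=x$ and $y_0=y$, and it depends holomorphically on $(\la,x,y)$. We have $|x_j|\leq\theta^{n-j}$ and $|y_j|\leq\theta^j$ for some $\theta<1$. Multiplying the factors $1+a$ and $1+b$ along the segment gives
\begin{equation}\label{eq:cross}
x_0=X_n(x,y)=u^{-n}x\,(1+O(\e_0)),\qquad y_n=Y_n(x,y)=s^ny\,(1+O(\e_0)),
\end{equation}
uniformly in $n$. By Cauchy's estimates, $u^n\fr_xX_n$ and $s^{-n}\fr_yY_n$ are close to $1$ for $|x|,|y|\leq3/4$.

\begin{lem}\label{lem:incl}
Let $D$ be a stable disk of $p$, written as a graph. Let $V$ be a holomorphic family of disks crossing $W^u(p)$ transversely at a point other than $p$. For large $n$, and over a fixed neighborhood of $\lo$, $F^{-n}(V)$ contains a graph $D_n$ that differs from $D$ by $u^{-n}e_n$, where $e_n$ is holomorphic and $|e_n|\asymp1$. The same holds for unstable disks, with $F^n$ and $s^n$.
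\end{lem}

\begin{proof}
After applying fixed iterates, $D$ lies in the $y$-axis and $V=\{x=v(\la,y)\}$ with $0<|v(\lo,0)|<1/2$. Then $D_n$ is given by
\begin{equation}\label{eq:pull}
x=X_n(\xi_n(y),y),\qquad\text{where }\ \xi_n(y)=v\big(Y_n(\xi_n(y),y)\big),
\end{equation}
and \eqref{eq:cross} applies.
\end{proof}

By (F1) we may take $V$ inside the stable manifold of any saddle. Thus \emph{generically unfolding tangencies can be approximated by generically unfolding tangencies of the same orders between the manifolds of any prescribed saddles}.

\begin{lem}\label{lem:split}
Suppose that at $\lo$ an unstable disk and a stable disk $D$ of $p$ have an isolated tangency at $z$. Let $D_n\subset W^s(p)$ be as in Lemma~\ref{lem:incl}.
\begin{enumerate}[{\rm(a)}]
\item At $\lo$ and for large $n$, $D_n$ meets the unstable disk transversely near $z$.
\item If $\lo\notin\TT$, then near $(\lo,z)$ the two original disks meet along a single graph over $\La$.
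\end{enumerate}
\end{lem}

\begin{proof}
Assertion (a) is a case of \cite[Lemma~6.4]{bls}. Indeed, let $k$ be the order. At a zero of $g-u^{-n}e_n$ we have $|\fr_tg|\asymp|u|^{-nk/(k+1)}$, which dominates $|u^{-n}\fr_te_n|$.

For (b), take a small ball around $\lo$ disjoint from $\TT$. By (a), any tangency with $D_n$ over this ball would be non-persistent, so there is none. Hence the zeros of $g-u^{-n}e_n$ form $k+1$ disjoint graphs. Their limits are the zeros of $g$. These limits agree at $\lo$, so they coincide by Hurwitz's theorem.
\end{proof}

Finally let $\lo\in\DD$. Iterating compact components into the chart, we find Jordan domains $E^\pm\Subset\dd$ such that
\begin{equation}\label{eq:gaps}
\begin{gathered}
G^+>0\ \text{ on }\fr E^+\times\{0\},\qquad G^->0\ \text{ on }\{0\}\times\fr E^-,\\
m^+:=\int_{E^+}dd^cG^+(\cdot,0)>0,\qquad m^-:=\int_{E^-}dd^cG^-(0,\cdot)>0.
\end{gathered}
\end{equation}
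These conditions persist near $\lo$. The same argument shows that stable and unstable disconnectedness are each open conditions.

\part{Independent tangencies}

\section{From bifurcations to a generic tangency}\label{sec:one}

\subsection{A criterion for weak stability}
The next statement is contained in \cite[Prop.~3.14]{dl} for the families called substantial there. We need it for all families.

\begin{prop}\label{prop:crit}
Let $\Omega\ni\lo$ be a ball. Let $\mathcal G$ be the set of holomorphic maps $\gamma:\Omega\to\cd$ with $\gamma(\la)\in K_\la$ for all $\la$. Assume that every saddle of $f_\lo$ is a limit of points $\gamma(\lo)$ with $\gamma\in\mathcal G$. Then the family is weakly stable in $\Omega$, and every saddle of every $f_\la$, $\la\in\Omega$, continues over $\Omega$ as a saddle.
\end{prop}

\begin{proof}
The set $\mathcal G$ is compact, so its values at $\lo$ cover $J^*_\lo$. An element of $\mathcal G$ through a saddle or a transverse homoclinic point agrees near $\lo$ with the natural continuation of that point \cite[Lemma~3.10]{dl}. Let $q\in\mathcal G$ pass through a saddle, and let $\gamma\in\mathcal G$ pass through one of its transverse homoclinic points. Then $q(\la)$ is fixed by $F_\la$ for all $\la$.

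The psh functions $\frac1n\log\norm{F^{\pm n}_\la\gamma(\la)-q(\la)}$ are locally bounded above by $o(1)$, and by a negative constant near $\lo$. By the two-constants theorem, $F_\la^{\pm n}\gamma(\la)$ tends to $q(\la)$ exponentially fast for every $\la\in\Omega$. Outside the proper analytic set $\{\gamma=q\}$, this forces $q(\la)$ to have an eigenvalue of modulus $<1$ and one of modulus $>1$. The functions $\log|u_q|$ and $-\log|s_q|$ are pluriharmonic and positive there. They extend continuously, hence pluriharmonically, to $\Omega$, and they stay positive by the minimum principle. So $q(\la)$ is always a saddle.

Saddles are simple fixed points, so distinct saddles have disjoint continuations. By (F2) these continuations are dense in $J^*_\la$ for every $\la$. Their closure is an equivariant branched holomorphic motion of $J^*$. Moreover the hypothesis now holds at every base point in $\Omega$, which gives the last assertion.
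\end{proof}

In particular all saddles persist near a weakly stable parameter. By (F2), $L$ is pluriharmonic there.

\subsection{Connected and disconnected Julia sets}

\begin{prop}\label{prop:dich}
\begin{enumerate}[{\rm(a)}]
\item Every parameter in $\DD\setminus\TT$ is weakly stable.
\item An open set of unstably connected maps is weakly stable, and so is an open set of stably connected maps.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\lo\in\DD\setminus\TT$ and let $p$ be a saddle. Choose a ball $\Omega\ni\lo$, disjoint from $\TT$, on which \eqref{eq:gaps} holds. View $E^+$ and $E^-$ as an unstable and a stable disk of $p$, and set
$$Z_n=\{(\la,z):\ \la\in\Omega,\ z\in E^+,\ F^n_\la(z)\in E^-\}.$$
Points of $Z_n$ have bounded orbits, so $z$ stays away from $\fr E^+$ and $F^n_\la(z)$ stays away from $\fr E^-$. Thus $Z_n\to\Omega$ is proper, with finite fibers. By Lemma~\ref{lem:split}(b) it is a covering. Hence $Z_n$ is a union of graphs belonging to $\mathcal G$, and so are its iterates.

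Both $E^+$ and $E^-$ contain transverse homoclinic points of $p$ \cite[Lemma~4.1]{dl}. Let $q$ be any saddle of $f_\lo$. By (F1) and the inclination lemma, forward iterates of $E^+$ contain disks converging to $W^u_{\rm loc}(q)$. Likewise backward iterates of $E^-$ contain disks converging to $W^s_{\rm loc}(q)$. So the iterates of the sets $Z_n$ accumulate on $q$, and Proposition~\ref{prop:crit} applies.

(b) In a family of unstably connected maps, $J^-\setminus K^+$ moves locally under a holomorphic motion that preserves the B\"ottcher function, hence $G^+$ \cite[Prop.~4.9]{dl}. A saddle $q$ is a limit of points of $W^u(q)\setminus K^+$. On the graphs through these points $G^-=0$ and $G^+\to0$. So the graphs subconverge to an element of $\mathcal G$ through $q$, and Proposition~\ref{prop:crit} applies. For stably connected maps, pass to the inverse.
\end{proof}

\subsection{Making the tangency generic}
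For dissipative families the following result is due to Dujardin \cite{d2}. The proof below needs no condition on the multipliers.

\begin{prop}\label{prop:generic}
Parameters with a generically unfolding quadratic homoclinic tangency are dense in $\TT$.
\end{prop}

\begin{proof}
Start with a non-persistent homoclinic tangency of a saddle $p$. Restrict the family to a small disk in which it is still non-persistent. Among all non-persistent homoclinic tangencies of $p$ in this disk, choose one of least order $k$, and call its parameter $0$. In the chart at $p$ it is a tangency between the $y$-axis and an unstable disk $x=g(\la,y)$, at a point $(0,y_*)$ with $|y_*|<1/2$.

Let $V=\{x=v(\la,y)\}$ be a family of disks crossing the $x$-axis. Put $x_V=v(0,0)$ and $\kappa_V=\fr_yv(0,0)$, and assume $|x_V|<3/4$. Let $g_n^V$ be $g$ minus the graph \eqref{eq:pull}. Then $g_n^V\to g$. If $V\subset W^s(p)$, Hurwitz's theorem shows that the discriminant of $g^V_n$ has isolated zeros tending to $0$. The corresponding tangencies have order at most $k$, hence exactly $k$. Therefore
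\begin{equation}\label{eq:min}
\text{if }V\subset W^s(p),\text{ then }g_n^V=\fr_yg_n^V=\dots=\fr_y^kg_n^V=0\text{ at some }(\la_n,y_n)\to(0,y_*).
\end{equation}

\smallskip\noindent\emph{Step 1: positive speed.}
Let $\Delta(\la)$ be the value of $g(\la,\cdot)$ at the zero of $\fr_y^kg$, and define $\Delta_n$ in the same way from $g^V_n$. Take $V\subset W^s(p)$ with $x_V\neq0$. The two zeros differ by $O(u^{-n})$, and $\fr_yg(0,y_*)=0$. Hence $\Delta_n=\Delta-u^{-n}c_n$, with $|c_n|\asymp1$ on a fixed neighborhood of $0$.

By \eqref{eq:min}, $\Delta_n(\la_n)=0$. So $\Delta\not\equiv0$, and $\la_n$ is non-zero and exponentially small. At $\la_n$ the logarithmic derivative of $\Delta$ has size $1/|\la_n|$, whereas that of $u^{-n}c_n$ is $O(n)$. Thus $\Delta_n'(\la_n)\neq0$. Replacing our tangency by this one, we may assume that $\fr_\la g(0,y_*)\neq0$. If $k=1$ we are done. We now assume $k\geq2$ and derive a contradiction.

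\smallskip\noindent\emph{Step 2: the effect of the slope of $V$.}
For any $V$ and large $n$, the system $g^V_n=\fr^k_yg^V_n=0$ has a unique solution $(\la_n,y_n)$ near $(0,y_*)$. The parameter $\la_n$ is exponentially small, so $u(\la_n)^n\sim u(0)^n$ and $s(\la_n)^n\sim s(0)^n$. Put $\rho=s(0)/u(0)$ and
$$\sigma_n(V)=\rho^{-n}\,\fr_yg^V_n(\la_n,y_n).$$
For the vertical line $\{x=\xi\}$ we write $g_n^\xi$ and $\sigma_n(\xi)$. The function $\sigma_n(\xi)$ is holomorphic in $\xi$. We claim that
\begin{equation}\label{eq:slope}
\sigma_n(V)=\sigma_n(\xi_n)-a_n\kappa_V+o(1),\qquad\text{with }\ \xi_n\to x_V,\quad\tfrac12\leq|a_n|\leq2,
\end{equation}
uniformly for $v$ in a bounded family.

Let $\xi_n$ be the value at $(\la_n,y_n)$ of the function $\xi_n(y)$ in \eqref{eq:pull}. At the parameter $\la_n$, the difference $g_n^{\xi_n}-g^V_n$ is $O(\rho^n)$ and vanishes at $y_n$. By \eqref{eq:cross}, its derivative at $y_n$ is $\rho^n(a_n\kappa_V+o(1))$, with $a_n$ close to $1$. So $(\la_n,y_n)$ solves $g_n^{\xi_n}=0$ exactly and $\fr_y^kg_n^{\xi_n}=0$ up to $O(\rho^n)$. The exact solution differs from it by $O(\rho^n)$ in $y$. It differs by only $o(\rho^n)$ in $\la$, because $\fr_yg(0,y_*)=0$. Since $k\geq2$ we also have $\fr_y^2g(0,y_*)=0$, so this displacement changes $\fr_yg_n^{\xi_n}$ by $o(\rho^n)$. This proves \eqref{eq:slope}.

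\smallskip\noindent\emph{Step 3: the slopes of stable disks are bounded.}
Put $N_n=1+\sup_{|\xi|\leq1/2}|\sigma_n(\xi)|$. Choose $r_1\in(1/2,3/4)$ so that for $|\xi|\leq r_1$ the disk $F^{-1}\{x=\xi\}$ crosses the $x$-axis in a fixed compact subset of $\{|x|<1/2\}$. By definition $\sigma_n(\xi)=\rho^{-1}\sigma_{n-1}(F^{-1}\{x=\xi\})$. So \eqref{eq:slope} gives
$$\sup_{|\xi|\leq r_1}|\sigma_n(\xi)|\lesssim N_{n-1}.$$
As $N_n\geq1$, we have $N_{n-1}\leq2N_n$ for infinitely many $n$. Along a subsequence, $\sigma_n/N_n$ therefore converges to a holomorphic function $\sigma$ on $\{|\xi|<r_1\}$.

Let $V\subset W^s(p)$ with $|x_V|<1/2$. By \eqref{eq:min} and \eqref{eq:slope}, $\sigma_n(\xi_n)=a_n\kappa_V+o(1)$. Suppose that $N_n\to\infty$ along the subsequence. Then $\sigma$ vanishes at all such points $x_V$, and these accumulate at $0$. So $\sigma\equiv0$, which contradicts $\sup_{|\xi|\leq1/2}|\sigma|=1$. Hence $\liminf N_n<\infty$, and the slopes $\kappa_V$ of all these disks are uniformly bounded.

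However, the orbit of the tangency contains a point of the $x$-axis with $|x|<1/2$. By Lemma~\ref{lem:split}(a), stable disks cross the axis transversely near that point with arbitrarily small angle, that is, with $\kappa_V$ arbitrarily large. This is the desired contradiction.
\end{proof}

\section{From one tangency to many}\label{sec:many}

\subsection{Varying moduli create tangencies}

\begin{lem}\label{lem:moduli}
Suppose that a quadratic tangency between an unstable disk of $q$ and a stable disk of $q'$ persists over a manifold $\Sigma$. Assume that $\log|s_q|/\log|u_{q'}|$ is not constant near $\lo\in\Sigma$. Let $D^u_n$ and $D^s_m$ approximate the two disks as in Lemma~\ref{lem:incl}. Then at parameters of $\Sigma$ arbitrarily close to $\lo$, some $D^u_n$ and $D^s_m$ have a tangency which is non-persistent in $\Sigma$.
\end{lem}

\begin{proof}
Write $s=s_q$ and $u=u_{q'}$. The difference of the two graphs is $g+s^ne_n-u^{-m}e'_m$, and $g$ has a non-degenerate critical point $t(\la)$ with critical value $0$. So the critical value of this difference is
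$$\Delta_{n,m}=s^ne_n(t(\la))-u^{-m}e'_m(t(\la))+O(|s|^{2n}+|u|^{-2m}).$$
Let $n,m\to\infty$ with $m/n\to\tau:=-\log|s(\lo)|/\log|u(\lo)|$. The pluriharmonic functions $h_1=\log|s|$ and $h_2=-\tau\log|u|$ agree at $\lo$ but not identically. So $h_1-h_2$ changes sign in every ball around $\lo$. Where $h_1\neq h_2$ we have $\frac1n\log|\Delta_{n,m}|\to\max(h_1,h_2)$. In particular $\Delta_{n,m}\not\equiv0$.

If infinitely many $\Delta_{n,m}$ had no zero in the ball, the functions $\frac1n\log|\Delta_{n,m}|$ would be pluriharmonic and bounded above. A limit would be pluriharmonic, equal to $h_1$ on one open set and to $h_2$ on another. This is impossible.
\end{proof}

\subsection{Some modulus always varies}\label{subs:rigid}

\begin{prop}\label{prop:rigid}
If a germ of submanifold $\Sigma$ at $\lo$ is not isospectral, then there are saddles $q,q'$ of $f_\lo$ such that $\log|s_q|/\log|u_{q'}|$ is not constant on $\Sigma$.
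\end{prop}

\begin{proof}
Suppose that all these ratios are constant. Then there is a pluriharmonic germ $h$, with $h(\lo)=1$, such that every multiplier $\rho$ of every saddle satisfies $\log|\rho|=a_\rho h$, where $a_\rho=\log|\rho(\lo)|$. Since $\Sigma$ is not isospectral, $h$ is not constant. Restrict to a disk on which $h=1+\operatorname{Re}w$, with $w$ holomorphic, non-constant and vanishing at $\lo$. As germs,
$$\rho=\rho(\lo)\,e^{a_\rho w}.$$
Formally, at $w=-1$ all these multipliers would have modulus $1$. We now find an actual map with this property.

The polynomial $\Pi_n(f,X)=\prod_{f^n(z)=z}\det(X-Df^n(z))$, taken with multiplicities, is monic of degree $2d^n$. Its coefficients are regular on $\HH$, because the fixed point scheme of $f^n$ is finite and flat over $\HH$. So all the germs $e^{a_\rho w}$ are algebraic over the field generated by the finitely many coefficients of $f_\la$. Exponentials $e^{aw}$ with rationally independent $a$ are algebraically independent. Hence the $a_\rho$ span a finite dimensional $\mathbb Q$-vector space. Let $a_1,\dots,a_j$ be a basis of it.

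For $M\geq1$ let $Z_M\subset\HH\times(\cc^*)^j$ be the Zariski closure of the germ
$$\la\longmapsto\big(f_\la,\ e^{a_1w/M},\dots,e^{a_jw/M}\big).$$
By algebraic independence, the projection of $Z_1$ to $(\cc^*)^j$ contains a non-empty Zariski open set. The real torus $\{|z_i|=e^{-a_i},\ 1\leq i\leq j\}$ is Zariski dense. So there is a point $(f_*,z)\in Z_1$ with $z$ on this torus.

Fix $n$, and let $S_n$ be the number of saddles fixed by $f_\lo^n$. Choose $M$ so that each of their $2S_n$ multipliers has the form $\rho(\lo)y^{\alpha_\rho}$, where $y_i=e^{a_iw/M}$ and $\alpha_\rho\in\mathbb Z^j$. Then $\prod_\rho(X-\rho(\lo)y^{\alpha_\rho})$ divides $\Pi_n(f,X)$ along the germ, hence on all of $Z_M$. The map $(f,y)\mapsto(f,y_1^M,\dots,y_j^M)$ is finite, so the image of $Z_M$ is closed and contains $Z_1$. At a point $(f_*,y)\in Z_M$ above $(f_*,z)$ we have $|\rho(\lo)y^{\alpha_\rho}|=e^{a_\rho}e^{-a_\rho}=1$.

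Thus for every $n$, at least $2S_n=(2-o(1))d^n$ of the $2d^n$ multipliers of $f_*^n$ have modulus $1$. This contradicts (F2) for $f_*$.
\end{proof}

Let us also compute the rank of the H\'enon family. Along a small ball in an isospectral germ, the continuation of a saddle keeps its multipliers, so it cannot ramify. By Proposition~\ref{prop:crit} these continuations exhaust the saddles of the nearby maps. So the unstable multiplier spectrum is constant on the ball. By \cite[Thm~A]{cd}, only finitely many H\'enon maps of degree $d$ share this spectrum. Hence isospectral germs are points, and $r=d$. In the same way, \cite[Thm~B]{cd} gives $r=\dim\La$ for the space of compositions in which all the $b_i$ are fixed.

\begin{prop}\label{prop:step}
Suppose that $f_\lo$ has $j$ generically unfolding quadratic homoclinic tangencies, where $1\leq j<r$. Then $\lo$ is a limit of parameters with $j+1$ such tangencies. It is also a limit of parameters in $\DD$ with $j$ such tangencies.
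\end{prop}

\begin{proof}
The locus of the $j$ tangencies has codimension less than $r$, so it is not isospectral. Let $q,q'$ be given by Proposition~\ref{prop:rigid}. Approximate the last tangency by one between $W^u(q)$ and $W^s(q')$. If the approximation is close enough, $\log|s_q|/\log|u_{q'}|$ is still non-constant on the new locus $\Sigma$, which we take to be connected.

Apply Lemma~\ref{lem:moduli} with $D_n^u$ and $D^s_m$ in the manifolds of one saddle. This gives a homoclinic tangency which is non-persistent in $\Sigma$. Proposition~\ref{prop:generic}, applied to the family $\Sigma$, gives a quadratic tangency whose splitting parameter has non-zero differential on $\Sigma$. We now have $j+1$ generically unfolding tangencies.

For the second assertion, choose a point of $W^u(q')\setminus K^+$ which is not critical for the restriction of $G^+$. Near it, $G^+$ is the real part of a holomorphic function of $(\la,z)$. Let $V$ be the level set of this function through the point. Then $G^+_\la$ is constant and positive on each disk $D^s_m\subset F^{-m}(V)$. A tangency between $D^s_m$ and an unstable disk is thus a critical point of $G^+$ on an unstable manifold. By Lemma~\ref{lem:moduli} and (F3), unstably disconnected maps are dense in $\Sigma$. By symmetry, so are stably disconnected maps. Both conditions are open, so $\DD\cap\Sigma$ is dense in $\Sigma$.

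In both cases a last approximation makes all the tangencies homoclinic.
\end{proof}

\subsection{Merging tangencies}
The following lemma is the holomorphic version of a construction in \cite{gts}.

\begin{lem}\label{lem:merge}
Suppose that at $\lo$ a saddle $p$ has two generically unfolding homoclinic tangencies, of orders $k$ and $1$. Then $\lo$ is a limit of parameters at which $p$ has a generically unfolding homoclinic tangency of order $k+1$.
\end{lem}

\begin{proof}
Restrict to a submanifold on which the $k+1$ splitting parameters are coordinates. In the chart at $p$, the first tangency is given by an unstable disk $x=g(\la,y)$, and the second by a stable disk $y=h(\la,x)$. Parameterize orbit segments of length $n$ by $(x,y)$ as in \eqref{eq:cross}. A segment starts on the first disk when $g_n:=g(y)-X_n(x,y)$ vanishes. It ends on the second when $h_n:=h(x)-Y_n(x,y)$ vanishes.

Let $(\tau,t)$ be the coordinates $(x,y)$, centered at the solution of $\fr_y^kg_n=\fr_xh_n=0$. Let $c_0,\dots,c_{k-1}$ be the first Taylor coefficients of $g_n(0,t)$, and put $c=h_n(0,0)$. Up to constant factors these functions of $\la$ converge to the splitting parameters. So they are coordinates, and they vanish at some $\la_n\to\lo$. When $\la-\la_n$, $t$ and $\tau$ are exponentially small,
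\begin{align*}
g_n&=\sum_{j<k}c_jt^j+(\alpha+o(1))\,t^{k+1}-(\alpha_n+o(1))\,u^{-n}\tau,\\
h_n&=c+(\alpha'+o(1))\,\tau^2-(\alpha'_n+o(1))\,s^nt.
\end{align*}
Here $\alpha\alpha'\neq0$, the numbers $\alpha_n,\alpha_n'$ are close to $1$, and $u,s$ are evaluated at $\la_n$.

Choose $a,b\neq0$ with $\alpha a^{k+1}=\alpha_nu^{-n}b$ and $\alpha'b^2=\alpha'_ns^na$. Both are exponentially small, since $|a|^{2k+1}\asymp|s|^n|u|^{-2n}$. Substitute $t=aT$, $\tau=bS$, $c_j=\alpha a^{k+1-j}C_j$ and $c=\alpha'b^2C$. The two curves converge, locally uniformly in all variables, to
$$S=Q(T):=T^{k+1}+\sum_{j<k}C_jT^j\qquad\text{and}\qquad S^2=T-C.$$
Put $w=T-C$ and $\phi(w)=\sqrt w$. A tangency of order $k+1$ between these curves is a solution of $Q^{(j)}(T)=\phi^{(j)}(w)$ for $0\leq j\leq k+1$. The equation for $j=k+1$ reads $(k+1)!=\phi^{(k+1)}(w)$. It has a solution $w\neq0$ for a suitable branch of $\phi$, and $\phi^{(k+2)}(w)\neq0$. The equation for $j=k$ then determines $T$, and the others determine $C_{k-1},\dots,C_0$ in turn. The system is triangular and this solution is non-degenerate. It therefore persists for large $n$, and gives a generically unfolding tangency of order exactly $k+1$.
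\end{proof}

\subsection{Proof of Theorems A and A$'$}
By Propositions~\ref{prop:generic} and~\ref{prop:step}, every point of $\TT$ is a limit of parameters with $k_1+\dots+k_l$ generically unfolding quadratic tangencies. We may take them all homoclinic to one saddle. Divide them into groups of sizes $k_1,\dots,k_l$. Merge each group by repeated use of Lemma~\ref{lem:merge}, each time working inside the locus of the tangencies not involved. This proves the first assertion of Theorem A$'$. The second is Proposition~\ref{prop:dich}(a).

For Theorem A it remains to find a weakly stable parameter in any non-empty open set $\Omega$ disjoint from $\TT$. If $\Omega$ meets $\DD$, use Proposition~\ref{prop:dich}(a). Otherwise $\Omega$ is covered by the two closed sets of stably and of unstably connected maps. One of them has interior points in $\Omega$, and Proposition~\ref{prop:dich}(b) applies.\qed

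\part{The bifurcation measure}

\section{A uniform tail estimate}\label{sec:tail}

For a point $z$ and a unit vector $v$, put
$$\Theta(z,v)=\sup_{l\geq0}\ \log\frac{\norm{Df^l(z)}}{\norm{Df^l(z)v}}\ \geq0.$$
This is the largest amount by which the growth of $v$ falls short of the norm.

\begin{prop}\label{prop:tail}
Assume that $|\Jac f_\lo|\leq1$. There are constants $\beta,C_0>0$ with the following property. For every $\la$ near $\lo$, the measure $\mu_\la$ lifts to an invariant probability measure $\hat\mu_\la$ on the projectivized tangent bundle such that
$$\int e^{\beta\Theta}\,d\hat\mu_\la\leq C_0\qquad\text{and}\qquad\int\log\norm{Df_\la(z)v}\,d\hat\mu_\la=L(\la).$$
\end{prop}

\begin{proof}
All constants below are uniform near $\lo$. For large $r_0$ the region $W=\{|y|\leq\max(|x|,r_0)\}$ is forward invariant. In it, $|x|$ increases under $f$ once $|x|\geq r_0$. Let $\psi$ be a smooth subharmonic function on $\cc$, equal to $\log|x|$ for $|x|\geq r_0$. Then $G^+-\psi(x)$ is bounded on $W$.

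Write $\gamma_j(t)=f^j(t,0)=(x_j(t),y_j(t))$, a polynomial map of degree $d^j$. Let $\nu$ be the probability measure $dd^cG^+(t,0)$. We have
\begin{equation}\label{eq:green}
G^+(t,0)=d^{-N}\psi(x_N(t))+O(d^{-N}).
\end{equation}
For $j\geq0$, $l\geq1$ and $a\geq0$, define
$$\zeta=\max\big(\log\norm{\gamma_j'}+a+1,\ \log\norm{\gamma'_{j+l}}\big)-\max\big(\log\norm{\gamma_j'}+a,\ \log\norm{\gamma'_{j+l}}\big).$$
Then $0\leq\zeta\leq1$. We have $\zeta=1$ where $\norm{\gamma'_{j+l}}\leq e^a\norm{\gamma_j'}$, and $\zeta=0$ where $\norm{\gamma'_{j+l}}\geq e^{a+1}\norm{\gamma_j'}$. In particular $\zeta$ has compact support. The total variation of $dd^c\zeta$ is at most $2d^{j+l}$. So \eqref{eq:green} with $N=j+l+i$ gives
$$\int\zeta\,d\nu=d^{-N}\int\zeta\,dd^c(\psi\circ x_N)+O(d^{-i}).$$
On the support of the last integrand, the orbit up to time $N$ stays in the closed bidisk of radius $r_0$. Hence $|x_N'|\leq A^ie^{a+1}\norm{\gamma_j'}$ there, where $A$ bounds $\norm{Df}$ on this bidisk. The area of $\gamma_j$ inside the bidisk is $O(d^j)$. It follows that
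$$\int\zeta\,d\nu\lesssim A^{2i}e^{2a}d^{-l-i}+d^{-i}.$$
Take $a=cl$ and $i=\lfloor cl\rfloor$, with $c>0$ small. Uniformly in $j$, we obtain
$$\nu\big\{\norm{\gamma'_{j+l}}\leq e^{cl}\norm{\gamma_j'}\big\}\lesssim d^{-cl}.$$

The measures $(\gamma_j)_*\nu=d^{-j}[\gamma_j(\cc)]\wedge dd^cG^+$ converge to $\mu$ \cite{bs1,bs3}. Lift them using the tangent directions of $\gamma_j$, and let $\hat\mu$ be a limit of Ces\`aro averages of the lifts. It is an invariant lift of $\mu$. Since the set below is open,
\begin{equation}\label{eq:ld}
\hat\mu\big\{\norm{Df^l(z)v}<e^{cl}\big\}\lesssim d^{-cl}.
\end{equation}

Along an orbit, use orthonormal frames whose first vector is parallel to the image of $v$. In these frames $Df$ is triangular, and multiplying the matrices gives
$$e^{\Theta(z,v)}\lesssim\sum_{l\geq0}\frac{|\Jac f|^l}{\norm{Df^l(z)v}^2}\qquad(z\in K).$$
Near $\lo$ we have $|\Jac f|\leq e^c$. So if $\norm{Df^l(z)v}\geq e^{cl}$ for all $l\geq l_0$, then $\Theta\lesssim l_0+1$. By \eqref{eq:ld} this condition fails on a set of measure $O(d^{-cl_0})$. The exponential moment follows.

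Finally $0\leq\int\log\norm{Df^l}\,d\mu-l\int\log\norm{Df(z)v}\,d\hat\mu\leq\int\Theta\,d\hat\mu$. Dividing by $l$ and letting $l\to\infty$ gives the formula for $L$.
\end{proof}

For a Borel set $B\subset\cd$, let $\int_B\Theta$ denote the $\hat\mu$-integral of $\Theta$ over the directions above $B$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int_B\Theta\ \leq\ \frac{\mu(B)}\beta\,\log\frac{C_0}{\mu(B)}.
\end{equation}

\section{From tangencies to Monge--Amp\`ere mass}\label{sec:mass}

\subsection{Many returns to a saddle}
Fix a saddle $p$ of $f_\lo$ and its chart. A \emph{branch of length $n$} over $\Omega$ is a holomorphic map $(X,Y):\Omega\times\dd^2\to\dd^2$ such that
$$f_\la^n\big(X(x,y),y\big)=\big(x,Y(x,y)\big).$$
The map $(x,y)\mapsto(X(x,y),y)$ is injective. So $\fr_xX$ does not vanish, and the image is an open set, which we call the \emph{source} of the branch. This map is a local inverse of $z\mapsto(x(f^nz),y(z))$. By the identity theorem, distinct branches of the same length have disjoint sources.

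\begin{lem}\label{lem:katok}
Let $\e>0$. There is a neighborhood $\Omega$ of $\lo$ such that for infinitely many $n$ there are at least $d^{(1-\e)n}$ branches of length $n$ over $\Omega$ satisfying, uniformly,
$$|X|,|Y|=o(1)\qquad\text{and}\qquad|\fr_xX|,|\fr_yY|\leq d^{-n/2}.$$
\end{lem}

\begin{proof}
By Katok's theorem, an ergodic hyperbolic measure of a $C^2$ diffeomorphism is approximated, in entropy and in Lyapunov exponents, by transitive locally maximal hyperbolic sets (\cite{k}; see \cite{acw} for arbitrary dimension). By (F1), $f_\lo$ has such a set $\Gamma$ with entropy greater than $(1-\e/2)\log d$, on which the rates of expansion and contraction are better than $d^{3/4}$.

Take a periodic point $q\in\Gamma$ and transverse heteroclinic orbits from $p$ to $q$ and from $q$ to $p$. Together with $\Gamma$ and the orbit of $p$, they form a compact hyperbolic set. It persists, with nearly the same rates, over a neighborhood $\Omega$ of $\lo$.

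Form pseudo-orbits of length $n$ from three pieces. The first is a central segment of the first heteroclinic orbit, of length about $\sqrt n$. The second is an orbit segment of $\Gamma$ that starts and ends near $q$. The third is a central segment of the second heteroclinic orbit, of length about $\sqrt n$. For large $n$ in a suitable arithmetic progression, at least $d^{(1-\e)n}$ of these pseudo-orbits are mutually separated by much more than the size of the jumps. The graph transform along each of them yields a branch, and these branches are distinct. The long stays near $p$ at both ends give $|X|,|Y|=o(1)$. The rates on $\Gamma$ give the bounds on the derivatives.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:mass}
Let $\dim\La=k$. Suppose that $\lo\in\DD$ has a generically unfolding quadratic homoclinic tangency, with locus $\Sigma$. If $k\geq2$, assume that $\lo\in\supp(dd^cL|_\Sigma)^{k-1}$. Then $\lo\in\supp(dd^cL)^k$.
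\end{prop}

Put $R=(dd^cL)^{k-1}$, and let $\omega$ be the Euclidean K\"ahler form of a chart at $\lo$. We use the Bedford--Taylor calculus for differences of bounded psh functions \cite[Chap.~III]{dem}. We also use a standard consequence of the continuity of $L$:
\begin{enumerate}[(P)]
\item If psh functions $v_n$ converge in $L^1_{\rm loc}$ to a psh function $v$, then $dd^cv_n\wedge R\to dd^cv\wedge R$, and $v_n\to v$ in $L^1_{\rm loc}(\omega\wedge R)$.
\end{enumerate}
For the second part of (P), modify $L$ so that it is smooth near the boundary of a ball. Approximate it uniformly by smooth psh functions that agree with it there, and integrate by parts against $|v_n-v|=2\max(v_n,v)-v_n-v$. Note also that $\omega\wedge R$ gives no mass to $\Sigma$, by the Chern--Levine--Nirenberg inequality.

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Passing to the inverse if necessary, we may assume that $|\Jac f_\lo|\leq1$. Suppose for a contradiction that $dd^cL\wedge R=0$ near $\lo$. Fix $\e>0$. Let $\Omega$ be a small ball around $\lo$ on which this equation, \eqref{eq:gaps}, Proposition~\ref{prop:tail} and Lemma~\ref{lem:katok} all hold. Let $n$ be large, as in that lemma, and put $\delta=d^{-n/2}$. The constants $C_1,C_2,C_3$ below do not depend on $\e$.

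\smallskip\noindent\emph{Step 1: boxes.}
The orbit of the tangency contains points $(x_*,0)$ and $(0,y_*)=f_\lo^{n_0}(x_*,0)$ in the chart at the saddle. Write $\Phi=(\Phi_1,\Phi_2)$ for $f^{n_0}_\la$ near $(x_*,0)$. Shrinking $\Omega$, choose a small disk $D\ni x_*$ in which $\Phi_1(\cdot,0)$ has two zeros and one critical point. Its critical value $\Delta(\la)$ is a reduced equation of $\Sigma$.

Let $b=((X,Y),(\tilde X,\tilde Y))$ be a pair of branches given by Lemma~\ref{lem:katok}, and put $g=f^{2n+n_0}$. For $(\xi,\eta)\in\dd^2$ and $x\in D$, set
$$h(x)=\Phi_1\big(x,Y(x,\eta)\big)-\tilde X\big(\xi,\Phi_2(x,Y(x,\eta))\big).$$
As $n\to\infty$, $h$ tends uniformly to $\Phi_1(\cdot,0)$. Each of its two zeros $x$ gives a point $z=(X(x,\eta),\eta)$. The orbit of $z$ follows the first branch, then $\Phi$, then the second branch, so that
$$z=(o(1),\eta),\qquad g(z)=(\xi,o(1)).$$
These points form an open set, on which $z\mapsto(\xi,\eta)$ is a proper map of degree $2$ onto $\dd^2$. Let $B_b$ be the preimage of $E^+\times E^-$. The boxes $B_b$ are pairwise disjoint.

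By \eqref{eq:gaps}, the boundary of $B_b$ does not meet $K$. So the indicator function of $B_b$ is locally constant near $\widehat K$. By Lemma~\ref{lem:psh}, the mass $m_b=\mu_\la(B_b)$ does not depend on $\la$. We claim that
\begin{equation}\label{eq:mb}
m_b\asymp d^{-2n},\qquad\text{and hence}\qquad\sum_bm_b\gtrsim d^{-2\e n}.
\end{equation}
Let $\chi^\pm$ be smooth, compactly supported in $E^\pm$, and equal to $1$ outside thin collars of $\fr E^\pm$. On $B_b$, the function $G^-$ is pluriharmonic where $\eta$ is in the collar, and $G^+\circ g$ is pluriharmonic where $\xi$ is in the collar. Therefore
$$d^{2n+n_0}m_b=\int_{B_b}G^-\,dd^c\chi^-(\eta)\wedge dd^c(G^+\circ g).$$
For a continuous $(1,1)$-form $\alpha$ with compact support in $E^-$, we have likewise
$$\int_{B_b}\alpha(\eta)\wedge dd^c(G^+\circ g)=\int_{B_b}(G^+\circ g)\,\alpha(\eta)\wedge dd^c\chi^+(\xi)=2m^+\int\alpha+o(1),$$
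because $G^+\circ g=G^+(\xi,0)+o(1)$. Since $G^-=G^-(0,\eta)+o(1)$, we get $d^{2n+n_0}m_b\to2m^+m^-$, uniformly in $b$. This proves \eqref{eq:mb}.

\smallskip\noindent\emph{Step 2: the derivative on a box.}
Let $\Delta_b(\la)$ be the critical value of $h$ for $\xi=\eta=0$. It tends to $\Delta$ uniformly in $b$. For general $(\xi,\eta)$ the critical value is $\Delta_b+O(\delta)$. So at a zero $x$ of $h$,
$$|h'(x)|^2\asymp|\Delta_b+O(\delta)|.$$
Along a branch, differentiating its defining relation gives
$$\fr_xX\cdot Df^n=\begin{pmatrix}1\\ \fr_xY\end{pmatrix}\begin{pmatrix}1&-\fr_yX\end{pmatrix}+O(\delta^2).$$
Let $\varrho=\fr_xX\cdot\fr_x\tilde X$. It is a non-vanishing holomorphic function of $(\la,z)$ on the box. The product of the row $(1,-\fr_y\tilde X)$, the matrix $D\Phi$ and the column $(1,\fr_xY)$ is exactly $h'(x)$. Hence $\varrho\,Dg$ equals $h'(x)$ times a matrix of norm $\asymp1$, plus $O(\delta^2)$. For large $n$, we conclude that on $B_b\cap K$:
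\begin{enumerate}[(a)]
\item $e^{-C_1n}\leq\norm{\varrho\,Dg}\lesssim1$, where $C_1$ depends only on bounds for $Df^{\pm1}$ on $K$;
\item $\norm{\varrho\,Dg}\lesssim\delta^{1/2}$ if $|\Delta_b(\la)|\leq\delta$;
\item for fixed $\la\notin\Sigma$, $\norm{\varrho\,Dg}\gtrsim|\Delta(\la)|^{1/2}$ for all $b$, once $n$ is large enough.
\end{enumerate}

\smallskip\noindent\emph{Step 3: cutting the cocycle.}
Fix $b$ and a large integer $M$. For $z\in K$, divide the times $\{0,\dots,M-1\}$ into blocks. Each time $i$ with $g^i(z)\in B_b$ is a block by itself. The other blocks are the maximal intervals of remaining times, and we call them \emph{free}. A block of length $l$ starting at $i$ has weight $\log\norm{Dg^l(g^iz)}$.

Let $M\Psi(\la)$ be the $\mu_\la$-integral of the total weight of the free blocks. The division into blocks is locally constant near $\widehat K$. So $\Psi$ is continuous and psh, by Lemma~\ref{lem:psh}.

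The total weight of all blocks is at least $\log\norm{Dg^M(z)v}$. It exceeds this quantity by at most the sum of the values of $\Theta$ at the starts of the blocks. A block starts at time $0$, or at a visit to $B_b$, or at a visit to $g(B_b)$. Integrate with respect to $\hat\mu$ and divide by $M$. For $M$ large enough, uniformly in $\la$, we get
\begin{equation}\label{eq:cut}
0\leq\Psi+\int_{B_b}\log\norm{Dg}\,d\mu-(2n+n_0)L\leq m_b+\int_{B_b}\Theta+\int_{g(B_b)}\Theta.
\end{equation}
Denote the middle expression by $m_b\mathcal E_b(\la)$. Write $\langle\cdot\rangle$ for the average over $b$ with weights $m_b$. Apply \eqref{eq:jensen} and \eqref{eq:mb}, first to one box and then to the union of all the boxes. For large $n$ and all $\la\in\Omega$ this gives
\begin{equation}\label{eq:err}
0\leq\mathcal E_b\leq C_2n,\qquad\langle\mathcal E_b\rangle\leq C_2\e n,\qquad\text{where } C_2=5\beta^{-1}\log d.
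\end{equation}

Let $e^C$ be an upper bound in (a), and define
\begin{align*}
\varphi_b&=\frac1n\Big(C-\frac1{m_b}\int_{B_b}\log\norm{\varrho\,Dg}\,d\mu+\mathcal E_b\Big)\\
&=\frac Cn+\frac1{nm_b}\Big(\Psi-\int_{B_b}\log|\varrho|\,d\mu-(2n+n_0)L\Big).
\end{align*}
By the second expression, $\varphi_b$ is a continuous psh function minus a multiple of $L$. Since $dd^cL\wedge R=0$, we obtain
\begin{equation}\label{eq:sub}
dd^c\varphi_b\wedge R\geq0.
\end{equation}
By the first expression, (a)--(c) and \eqref{eq:err},
\begin{equation}\label{eq:peak}
0\leq\varphi_b\leq C_3,\qquad\varphi_b\geq\tfrac15\log d\ \text{ on }\{|\Delta_b|\leq\delta\},\qquad\limsup_{n\to\infty}\,\langle\varphi_b\rangle\leq C_2\e\ \text{ off }\Sigma.
\end{equation}
Thus a typical $\varphi_b$ has a ridge near $\Sigma$. We show that this is incompatible with \eqref{eq:sub}.

\smallskip\noindent\emph{Step 4: a submean inequality.}
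Let $\chi\geq0$ be smooth and compactly supported in $\Omega$, with $\chi(\lo)=1$. By hypothesis $I:=\int\chi^2[\Sigma]\wedge R>0$. Write $\varphi=\varphi_b$ and expand:
\begin{align*}
dd^c(\chi^2\varphi^2)={}&2\chi^2\varphi\,dd^c\varphi+2(\chi\,d\varphi+2\varphi\,d\chi)\wedge(\chi\,d^c\varphi+2\varphi\,d^c\chi)\\
&+\varphi^2\big(dd^c(\chi^2)-8\,d\chi\wedge d^c\chi\big).
\end{align*}
By \eqref{eq:sub} and \eqref{eq:peak}, $dd^c(\chi^2\varphi^2)\wedge R\geq-C_\chi\,\omega\wedge R$, where $C_\chi$ does not depend on $n$ or $b$. For $t\geq\delta$ put
$$\ell_b=\log\max(|\Delta_b|,\delta),\qquad\ell_{b,t}=\tfrac12\log(|\Delta_b|^2+t^2),\qquad\ell_t=\tfrac12\log(|\Delta|^2+t^2).$$
We have $\ell_{b,t}\geq\ell_b$, and $dd^c\ell_b$ is supported in $\{|\Delta_b|=\delta\}$. Integration by parts gives
\begin{align*}
\big(\tfrac15\log d\big)^2\int\chi^2\,dd^c\ell_b\wedge R&\leq\int\chi^2\varphi_b^2\,dd^c\ell_b\wedge R\\
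&\leq C_3\int\chi^2\varphi_b\,dd^c\ell_{b,t}\wedge R+C_\chi\int_{\supp\chi}(\ell_{b,t}-\ell_b)\,\omega\wedge R.
\end{align*}
Average over $b$ and let $n\to\infty$ with $t$ fixed. Uniformly in $b$, we have $\ell_b\to\log|\Delta|$ in $L^1_{\rm loc}$ and $\ell_{b,t}\to\ell_t$ in $C^2_{\rm loc}$. By (P), \eqref{eq:peak} and Fatou's lemma,
$$\big(\tfrac15\log d\big)^2I\leq C_2C_3\,\e\int\chi^2\,dd^c\ell_t\wedge R+C_\chi\int_{\supp\chi}(\ell_t-\log|\Delta|)\,\omega\wedge R.$$
Letting $t\to0$ gives $(\frac15\log d)^2I\leq C_2C_3\,\e I$. Since $I>0$, this is false for small $\e$.
\end{proof}

\subsection{Proof of Theorem B}
Let $r\geq2$. By Propositions~\ref{prop:generic} and~\ref{prop:step}, $\TT\cap\DD$ is dense in $\TT$. Since $\DD$ is open, Theorem A$'$ shows that every point of $\TT$ is a limit of parameters $\lo\in\DD$ with $r$ generically unfolding quadratic homoclinic tangencies.

Through such a $\lo$, take a submanifold $\La_r$ on which the splitting parameters $\Delta_1,\dots,\Delta_r$ are coordinates. Let $\La_k=\La_r\cap\{\Delta_{k+1}=\dots=\Delta_r=0\}$. Applying Proposition~\ref{prop:mass} to $\La_1,\dots,\La_r$ in turn, we find that $\lo\in\supp(dd^cL|_{\La_r})^r$.

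Suppose that $(dd^cL)^r$ vanished near $\lo$ in $\La$. View $\La_r$ as a fiber of a local submersion. By slicing, the Monge--Amp\`ere measure of $L$ would vanish on almost every fiber, hence on every fiber because $L$ is continuous. This is a contradiction. Therefore $\TT\subset\supp(dd^cL)^r\subset\supp(dd^cL)^k$ for $k\leq r$.

Now assume that the family is dissipative, and work in $\La\setminus\TT$. By (F3), a parameter with $L>\log d$ lies in $\DD$. It is weakly stable by Proposition~\ref{prop:dich}(a), so $L$ is pluriharmonic near it. Hence for $\e>0$ the function $\max(L,\log d+\e)$ is locally the maximum of a pluriharmonic function and a constant. The square of its $dd^c$ therefore vanishes. Since $L\geq\log d$, letting $\e\to0$ gives $(dd^cL)^2=0$ outside $\TT$.\qed

\subsection{Proof of Corollary C}
The space of dissipative H\'enon maps of degree $d$ has rank $d\geq2$, by \S\ref{subs:rigid}. Generically unfolding tangencies are non-persistent. So Theorems A$'$ and B show that each of the three sets equals $\TT$. This set lies in the bifurcation locus, because $L$ is pluriharmonic near weakly stable parameters. The reverse inclusion holds in $\DD$ by Theorem A$'$, and in the region $|\Jac f|<d^{-2}$ by \cite{dl}.\qed

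\begin{thebibliography}{BLS2}

\bibitem[AB]{ab} M. Astorg, F. Bianchi, \emph{Higher bifurcations for polynomial skew products}, arXiv:2007.00770.

\bibitem[ACW]{acw} A. Avila, S. Crovisier, A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).

\bibitem[BB]{bb} G. Bassanelli, F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\mathbb P^k$}, J. Reine Angew. Math. 608 (2007), 201--235.

\bibitem[BLS1]{bls} E. Bedford, M. Lyubich, J. Smillie, \emph{Polynomial diffeomorphisms of $\cd$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993), 77--125.

\bibitem[BLS2]{bls2} E. Bedford, M. Lyubich, J. Smillie, \emph{Distribution of periodic points of polynomial diffeomorphisms of $\cd$}, Invent. Math. 114 (1993), 277--288.

\bibitem[BS1]{bs1} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\cd$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

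\bibitem[BS3]{bs3} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\cd$. III: Ergodicity, exponents and entropy of the equilibrium measure}, Math. Ann. 294 (1992), 395--420.

\bibitem[BS6]{bs6} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\cd$. VI: Connectivity of $J$}, Ann. of Math. 148 (1998), 695--735.

\bibitem[BE]{be} X. Buff, A. Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex dynamics: families and friends, A K Peters, 2009.

\bibitem[BCS]{bcs} J. Buzzi, S. Crovisier, O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022), 767--849.

\bibitem[CD]{cd} S. Cantat, R. Dujardin, \emph{Multiplier rigidity for complex H\'enon maps}, arXiv:2603.09445.

\bibitem[De]{dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[D1]{d1} R. Dujardin, \emph{Continuity of Lyapunov exponents for polynomial automorphisms of $\cd$}, Ergodic Theory Dynam. Systems 27 (2007), 1111--1133.

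\bibitem[D2]{d2} R. Dujardin, \emph{Degenerate homoclinic bifurcations in complex dimension 2}, arXiv:2306.08160.

\bibitem[DL]{dl} R. Dujardin, M. Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\cd$}, Invent. Math. 200 (2015), 439--511; arXiv:1305.2898.

\bibitem[FM]{fm} S. Friedland, J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[G]{g} T. Gauthier, \emph{Strong bifurcation loci of full Hausdorff dimension}, arXiv:1103.2656.

\bibitem[GTS]{gts} S. Gonchenko, D. Turaev, L. Shilnikov, \emph{Homoclinic tangencies of an arbitrary order in Newhouse domains}, J. Math. Sci. 105 (2001), 1738--1778.

\bibitem[HO]{ho} J. Hubbard, R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain II: projective and inductive limits of polynomials}, in Real and complex dynamical systems, Kluwer, 1995, 89--132.

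\bibitem[K]{k} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[P]{p} J. Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

\bibitem[T]{t} F. Takens, \emph{Abundance of generic homoclinic tangencies in real-analytic families of diffeomorphisms}, Bol. Soc. Brasil. Mat. 22 (1992), 191--214.

\end{thebibliography}

\end{document}
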